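# Super-roughness in a random environment: an exact solution by spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar integer-valued height functions in a short-range random environment are predicted to be *super-rough*: in a region of size $L$ the height variance should grow like $\log^2L$, not $\log L$. We prove this for the ground state of the standard model of the phenomenon, the discrete Gaussian surface on a random substrate. The variance is asymptotic to $\log^2L/(16\pi^2)$, the height is asymptotically normal, and the field divided by $\sqrt{\log L}$ converges to a Gaussian free field. The results apply to a soft-core dimer model on the Aztec diamond with two-dimensional disorder. We also prove the predicted variances of order $\log L$ in dimension three and $\log\log L$ in dimension four. The proofs rest on an exact representation of the ground state by a uniform spanning tree.

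## 1. Introduction

### 1.1 The question and the model

Bufetov, Petrov and Zografos [BPZ] studied domino tilings of the Aztec diamond with random weights that are constant along rows. They found Brownian height fluctuations of order $\sqrt L$. The problem behind their work is to find the fluctuations when the environment is random in both directions.

Here physicists predict a variance of order $\log^2L$, following Cardy–Ostlund [CO] and Toner–DiVincenzo [TD]. The prediction has been tested numerically on disordered dimers and on the following model, which is believed to be in the same universality class [ZMS, RB, P+].

Let $D\subset\mathbb R^d$ be a bounded convex open set containing $0$. Let $\Lambda$ be the connected component of $0$ in $LD\cap\mathbb Z^d$. Functions on $\Lambda$ are extended by zero. Let $(a_x)_{x\in\Lambda}$ be independent and uniform on $[0,1)$. The **ground state** $\varphi$ is the almost surely unique minimizer of
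$$\tfrac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2\qquad\text{subject to }\varphi_x\in a_x+\mathbb Z\text{ for all }x\in\Lambda .$$
In law, nonzero boundary values only add their harmonic extension to $\varphi$.

For $d=3$ this is a scalar model of the Bragg glass, with predicted variance of order $\log L$ [N, GL]. For $d=4$ the prediction is $\log\log L$ [CGL].

### 1.2 Previous rigorous results

- Dembin, Elboim, Hadas and Peled [DEHP] proved upper bounds for ground states in periodic disorder. They bound $\mathbb E|\varphi_0|$ by constants times $L^{1/2}$, $L^{1/4}$, $\log L$ and $1$ for $d=2,3,4$ and $d\ge5$, respectively.
- Garban and Sepúlveda [GS] proved a variance lower bound of order $\log L$ for this model in $d=2$ at high temperature. They record super-roughness at low temperature as a conjecture.
- For dimers, [BPZ] and Moulard–Toninelli [MT] treat layered disorder. Duits and Van Peski [DVP] treat independent Gamma weights. They determine the free energy and the fluctuation scale of the turning points, but not the bulk height fluctuations.

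To my knowledge, super-roughness has not been proved for any model in this class, and the predictions for $d=3,4$ have also remained open.

### 1.3 New results

Throughout, $\varepsilon_0>0$ is a small constant depending on $D$.

**Theorem 1 (super-roughness).** Let $d=2$.

(a) As $L\to\infty$,
$$\operatorname{Var}\varphi_0=\frac{\log^2L}{16\pi^2}+O(\log^{3/2}L),\qquad \frac{4\pi\varphi_0}{\log L}\Rightarrow\mathcal N(0,1).$$

(b) Uniformly for $2\le|y|\le\varepsilon_0L$,
$$\operatorname{Var}(\varphi_0-\varphi_y)=\frac{\log^2|y|}{8\pi^2}+O(\log^{3/2}|y|).$$
The standardized increment converges to $\mathcal N(0,1)$ as $|y|\to\infty$.

(c) Let $G_D$ be the Dirichlet Green function of $D$. For $F\in C_c^\infty(D)$,
$$\sqrt{\frac{4\pi}{\log L}}\;\frac1{L^2}\sum_xF(x/L)\varphi_x\Rightarrow\mathcal N\Big(0,\iint F(s)G_D(s,t)F(t)\,ds\,dt\Big).$$
By linearity, this is convergence of finite-dimensional distributions to those of the Gaussian free field.

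Physicists write $\operatorname{Var}(2\pi(\varphi_0-\varphi_y))\simeq A\log^2|y|$, and have computed $A$ perturbatively near the critical temperature [P+]. Part (b) gives the exact zero-temperature value $A=1/2$.

**Theorem 2 (higher dimensions).** For large $L$, and large $|y|\le\varepsilon_0L$:

| | $\operatorname{Var}\varphi_0$ | $\operatorname{Var}(\varphi_0-\varphi_y)$ |
|---|---|---|
| $d=3$ | $\asymp\log L$ | $\asymp\log\lvert y\rvert$ |
| $d=4$ | $\asymp\log\log L$ | $\asymp\log\log\lvert y\rvert$ |

For $d\ge5$ both variances are bounded, in agreement with [DEHP].

Theorem 1 can be stated for dimers. A *soft dimer configuration* on the Aztec diamond graph of order $L$ assigns an integer $m_e$ to each edge, with sum $1$ at every vertex. Attach independent uniform variables $a_x\in[0,1)$ to the bounded faces, and $0$ to the outer face. Orient edges from white to black and set $w_e=a_{\mathrm{left}(e)}-a_{\mathrm{right}(e)}$. The energy is
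$$\mathcal H(m)=\sum_e w_em_e+\tfrac12\sum_e m_e(m_e-1).$$
The second sum vanishes exactly on domino tilings. So this is the domino model in a bounded, finite-range random environment, with the hard-core rule replaced by a finite penalty.

**Corollary 3.** The centered height function of the minimizer of $\mathcal H$, normalized to have integer steps, satisfies Theorem 1 with $D=\{|s_1|+|s_2|<1\}$.

All these results are at zero temperature. Positive temperature and hard-core dimers with i.i.d. weights remain open.

### 1.4 Method and credit

The ground state is uniform on the Voronoi cell of the cut lattice of a graph. The geometry of this cell is classical [BHN, A]. So are tilings of zonotopes by parallelepipeds [S] and their description by cycle orientations [BBY]. De Jong and Shokrieh [dJS] used such a tiling to compute the mean squared norm on the Voronoi cell of the flow lattice.

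Our starting point is that this geometry solves the disordered model (Section 2). We then express the covariance through branch points of the spanning tree (Section 3) and estimate their law (Section 4). In the plane we also obtain a determinant formula for the Laplace transform (Section 6).

### 1.5 Notation and standard facts

Let $\mathbb G$ be the graph obtained by identifying $\mathbb Z^d\setminus\Lambda$ to one vertex $o$. Its edge set $E$ consists of the edges meeting $\Lambda$, each given an orientation. Functions vanish at $o$. Write $\nabla:\mathbb R^\Lambda\to\mathbb R^E$ for the gradient, $\Delta=\nabla^*\nabla$, and $G=\Delta^{-1}$. We identify an oriented path or cycle with its signed indicator in $\mathbb R^E$.

Put $\langle x\rangle=1+|x|$, $B_r(p)=\{q:|q-p|_\infty\le r\}$ and $B_r=B_r(0)$.

We use the undirected and directed matrix-tree theorems, Wilson's algorithm, and the following facts.

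**(F1)** Identifying vertices of a finite network can only increase the probability of a decreasing event for its weighted spanning tree on the remaining edges. This follows from the Feder–Mihail theorem [LP, Chapters 4 and 10].

**(F2)** Let $S,S'$ be independent transient Markov chains with the same transition probabilities, and let $\mathrm{LE}$ denote loop erasure. Then [LPS]
$$\mathbb P(\mathrm{LE}(S)\cap S'\ne\emptyset)\ge2^{-8}\,\mathbb P(S\cap S'\neq\emptyset).$$
This covers killed chains: send a killed chain along one of $k$ extra rays chosen uniformly, and let $k\to\infty$.

**(F3)** For simple random walk, $\mathbb E\operatorname{Cap}(S[0,n])$ is of order $\sqrt n$ for $d=3$ and $n/\log n$ for $d=4$ [ASS].

**(F4)** We use the usual random walk estimates of [LL]. For $d\ge3$, $G(0,p)\lesssim\langle p\rangle^{2-d}$, with a matching lower bound for $|p|\le\varepsilon_0L$. For $d=2$, the potential kernel $\Gamma$ satisfies $\Delta\Gamma=-\delta_0$ on $\mathbb Z^2$ and
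$$\Gamma(p)=\tfrac1{2\pi}\log|p|+\mathrm{const}+O(|p|^{-2}).$$

**(F5)** If $h$ vanishes off $\Lambda$ and is harmonic on $\Lambda\cap B_s(p)$, then $|\nabla h|\lesssim s^{-1}\max_{B_{s+1}(p)}|h|$ on edges at $p$. This combines the interior gradient estimate with gambler's ruin in a supporting half-space of $LD$.

## 2. The exact solution

Fix $\lambda\in\mathbb R^E$ with $\langle\lambda,C\rangle\ne0$ for every cycle $C$. For a spanning tree $T$ and $e\notin T$, let $C_{T,e}$ be the cycle in $T\cup\{e\}$, oriented along $e$. Set
$$\sigma_T(e)=\operatorname{sign}\langle\lambda,C_{T,e}\rangle .$$

**Theorem 4.** Let $T$ be a uniform spanning tree of $\mathbb G$. Given $T$, let $\eta_e$, $e\in T$, be independent and uniform on $(-\frac12,\frac12)$. For $e\notin T$ let $\eta_e=\frac12\sigma_T(e)$. Then
$$\varphi\overset{d}{=}G\nabla^*\eta .$$

*Proof.* Consider the Voronoi cell
$$\mathcal V=\{u\in\mathbb R^\Lambda:\|\nabla u\|\le\|\nabla(u+n)\|\text{ for all }n\in\mathbb Z^\Lambda\}.$$
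Up to null sets it is a fundamental domain for $\mathbb Z^\Lambda$, so it has volume $1$. The ground state is the representative of $a$ in $\mathcal V$. Hence $\varphi$ is uniform on $\mathcal V$.

Let $Q_T$ be the set of possible values of $\eta$ given $T$, and put $P_T=G\nabla^*Q_T$. The incidence matrix of a spanning tree, with $o$ omitted, has determinant $\pm1$. Thus $P_T$ has volume $1/\det\Delta$, and given $T$ the point $G\nabla^*\eta$ is uniform on $P_T$. There are $\det\Delta$ spanning trees. It therefore suffices to show that the $P_T$ are disjoint subsets of $\mathcal V$.

If $u=G\nabla^*\eta$ with $\|\eta\|_\infty\le\frac12$, and $n\in\mathbb Z^\Lambda$, then
$$|\langle\nabla u,\nabla n\rangle|=|\langle\eta,\nabla n\rangle|\le\tfrac12\|\nabla n\|_1\le\tfrac12\|\nabla n\|^2 .$$
So $u\in\mathcal V$.

Next let $\eta\in Q_T$ and $\eta'\in[-\frac12,\frac12]^E$ satisfy $\nabla^*\eta=\nabla^*\eta'$. Their difference lies in the cycle space, so it equals $\sum_{e\notin T}(\eta_e-\eta'_e)C_{T,e}$. Therefore
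$$\langle\lambda,\eta-\eta'\rangle=\sum_{e\notin T}(\eta_e-\eta'_e)\langle\lambda,C_{T,e}\rangle\ge0 .$$
Every term is nonnegative, and equality forces $\eta=\eta'$. If also $\eta'\in Q_{T'}$, the reverse inequality holds by symmetry. Then $\eta=\eta'$ and $T=\{e:|\eta_e|<\frac12\}=T'$. ∎

For $g\in\mathbb R^\Lambda$ define
$$X(g)=\sum_x\varphi_x\,\Delta g(x)\overset d=\langle\nabla g,\eta\rangle .$$
In particular $\varphi_x=X(G(x,\cdot))$. Since $\mathcal V=-\mathcal V$, every $X(g)$ has mean zero.

## 3. The covariance

A *theta graph with ends* $p\ne q$ is a union of three edge-disjoint paths from $p$ to $q$ that share no other vertices. Define
$$\Theta(p,q)=\frac{\#\{\text{connected spanning subgraphs with }|\Lambda|+2\text{ edges containing a theta graph with ends }p,q\}}{\#\{\text{spanning trees}\}} .$$
Either end may be $o$.

**Proposition 5.** With $c_e=\frac14-\frac16\mathbb P(e\in T)\in[\frac1{12},\frac14]$,
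$$\operatorname{Var}X(g)=\sum_ec_e\nabla g(e)^2+\frac12\sum_{\{p,q\}}\Theta(p,q)\,(g(p)-g(q))^2. \tag{1}$$

*Proof.* Expand $\mathbb E\langle\nabla g,\eta\rangle^2$. The diagonal terms give the first sum. The others give
$$\frac1{4\det\Delta}\sum_T\ \sum_{\substack{e,e'\notin T\\ e\ne e'}}\sigma_T(e)\nabla g(e)\;\sigma_T(e')\nabla g(e').$$
Group the terms by $H=T\cup\{e,e'\}$. Either $H$ has exactly two cycles, which are edge-disjoint, or its cycles form a theta graph.

In the first case $e$ runs over one cycle and $e'$ over the other. The factor $\sigma_T(e)\nabla g(e)$ is the increment of $g$ along $e$ in a fixed orientation of that cycle. These increments sum to zero.

In the second case label the three paths from $p$ to $q$ so that $\langle\lambda,\gamma_1\rangle<\langle\lambda,\gamma_2\rangle<\langle\lambda,\gamma_3\rangle$. Then $e\in\gamma_i$ and $e'\in\gamma_j$ with $i\ne j$. Let $k$ be the third index. Now $\sigma_T(e)\nabla g(e)$ is $\operatorname{sign}(i-k)$ times the increment of $g$ along $e$ in the direction of $\gamma_i$. The sums along the paths telescope, so $H$ contributes
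$$(g(q)-g(p))^2\sum_{i\ne j}\operatorname{sign}(i-k)\operatorname{sign}(j-k)=2(g(q)-g(p))^2.\qquad∎$$

Let $\operatorname{med}(x,y,z)$ be the unique vertex lying on all three paths of $T$ between pairs of $x,y,z$. For any vertices $p\ne q$ of $\mathbb G$,
$$6\,\Theta(p,q)=\sum_{e=pp',\ e'=pp''}\mathbb P\big(e,e'\notin T,\ \operatorname{med}(p,p',p'')=q\big), \tag{2}$$
where the sum is over ordered pairs of distinct edges at $p$. Indeed, deleting an ordered pair of the three theta edges at $p$ gives a tree with this median. Adding the two edges back is the inverse operation. If $q\notin\{p,p',p''\}$, the condition $e,e'\notin T$ is automatic.

## 4. The tail of $\Theta$

Set
$$\kappa(r)=\begin{cases}1&d=2,\\ r&d=3,\\ r^2/\log(2r)&d=4,\\ r^2&d\ge5,\end{cases}\qquad t(p,r)=\sum_{q\notin B_r(p)}\Theta(p,q).$$
The sum includes $q=o$. By (2), $t(p,0)\lesssim1$.

**Proposition 6.** Let $r\ge1$ be an integer.

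1. If $B_r(p)\subset\Lambda$, then $t(p,r)\lesssim\kappa(r)/r^2$.
2. If $d\in\{3,4\}$ and $B_{3r}(p)\subset\Lambda$, then $t(p,r)\gtrsim\kappa(r)/r^2$.

*Proof.* Consider the uniform spanning tree of $B_r(p)$ with wired boundary. Let $\alpha(r)$ be the probability that the paths from $p,p',p''$ to the root meet only at the root, summed over ordered pairs of distinct neighbors $p',p''$ of $p$.

Equivalently, the three sites lie in distinct components of the tree restricted to $B_r(p)$. This is a decreasing event. By (F1), $\alpha$ is nonincreasing. If the median in $\mathbb G$ is outside $B_r(p)$, this event occurs. So (2) and (F1) give
$$6\,t(p,r)\le\alpha(r)\qquad\text{when }B_r(p)\subset\Lambda. \tag{3}$$

For $d=3,4$ we also need
$$\sup_x\mathbb E_x\operatorname{Cap}(S[0,\infty)\cap B_r)\lesssim\kappa(r). \tag{4}$$
To prove this, cover the visits to $B_r$ by successive time blocks of length $r^2$, each starting at a visit. By transience the expected number of blocks is bounded. Subadditivity of capacity, the strong Markov property and (F3) give (4).

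**Step 1: $\alpha(r)\lesssim\kappa(r)/r^2$.** This is trivial for $d\ge5$. For $d\le4$ we count branch points from the boundary, in the spirit of Burton and Keane.

Work in the wired box $B_{3r}$. For $p\in B_r$ we have $B_{3r}\subset B_{4r}(p)$. So (F1) and (2) give
$$|B_r|\,\alpha(4r)\le6\sum_{p\in B_r}\Theta(p,o).$$
Now apply (2) at the vertex $o$. For a boundary edge $e$, let $x_e$ be its inner endpoint, and let $S^e$ be a walk from $x_e$ stopped at $o$. Take these walks independent. By Wilson's algorithm, $\operatorname{med}(o,x_e,x_{e'})$ is distributed as the point where $S^{e'}$ first hits $\mathrm{LE}(S^e)$. Hence
$$|B_r|\,\alpha(4r)\le\sum_{e\ne e'}\mathbb P(S^e\cap S^{e'}\cap B_r\ne\emptyset).$$

For $A\subset B_r$, the sum $\sum_e\mathbb P(S^e\text{ hits }A)$ is the effective conductance $\mathcal C(A)$ from $A$ to $o$. Applying this twice bounds the right side by
$$\mathcal C(B_r)\sup_{x\in B_r}\mathbb E_x\,\mathcal C(S\cap B_r).$$
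We have $\mathcal C(A)\le\mathcal C(B_r)\lesssim r^{d-2}$, which suffices for $d=2,3$. For $d=4$, a walk that leaves $B_{3r}$ avoids $B_r$ forever with probability bounded below. So $\mathcal C(A)\lesssim\operatorname{Cap}(A)$, and (4) applies.

In each case $r^d\alpha(4r)\lesssim r^{d-2}\kappa(r)$. With (3) this proves part 1.

**Step 2: $\alpha(r)\gtrsim\kappa(r)/r^2$ for $d=3,4$.** Let $R=Mr$, with $M$ a large constant, and let $\mu=R^{-2}$. In a large wired box $B_n$, join every site to $o$ by an extra *ghost edge* of conductance $\mu$. Take the weighted spanning tree.

For sites $x,y$, put $p=\operatorname{med}(o,x,y)$. If $p\neq o$, let $\zeta$ be the last site on the path from $p$ to $o$. Call the ordered pair $(x,y)$ *good* if $p\ne o$, $B_r(p)\subset B_n$, and $x,y,\zeta\notin B_r(p)$.

For a good pair, let $p',p''$ be the neighbors of $p$ on the tree paths towards $x,y$. Delete $pp'$ and $pp''$, and insert the ghost edges at $x$ and $y$. This multiplies the weight of the tree by $\mu^2$. The new tree and $(p,p',p'')$ determine the old tree and $(x,y)$.

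Restrict the new tree to the edges inside $B_r(p)$ and the ghost edges at sites of $B_r(p)$. In this restriction $p,p',p'',o$ lie in four distinct components. By (F1), wiring the outside of $B_r(p)$ increases the probability of this event. In Wilson's algorithm for the wired graph, the event requires three walks to leave the box unkilled, each avoiding the earlier loop erasures. Its probability, summed over $p',p''$, is thus at most $\alpha(r)$. Consequently
$$\alpha(r)\ge\mu^2\,\frac{\mathbb E\,\#\{\text{good pairs}\}}{|B_n|}.$$

Let $S^x$, $x\in\mathbb Z^d$, be independent walks on $\mathbb Z^d$, killed at each step with probability $\mu/(2d+\mu)$. Let $S$ be an independent copy of $S^0$, with last site $\zeta$. As $n\to\infty$, Wilson's algorithm and Fatou's lemma give
$$\alpha(r)\ge R^{-4}\sum_y\mathbb P\big(S^y\text{ first hits }\mathrm{LE}(S)\text{ at a site }p\text{ with }0,y,\zeta\notin B_r(p)\big). \tag{5}$$

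Let $\operatorname{Cap}_\mu(A)$ be the sum over $x\in A$ of the probability that $S^x$ does not return to $A$. The last-exit decomposition gives
$$\sum_y\mathbb P(S^y\text{ hits }A)\asymp R^2\operatorname{Cap}_\mu(A).$$
Always $\operatorname{Cap}_\mu\ge\operatorname{Cap}$. For $A\subset B_R$ the two capacities are comparable, because the two Green functions are comparable on $B_R\times B_R$.

Without the restriction on $p$, the sum in (5) is at least $cR^2\kappa(R)$, by (F2) and (F3). We bound the three excluded cases.

- If $0\in B_r(p)$, then $S^y$ hits $S\cap B_r$. By (4) this contributes at most $CR^2\kappa(r)$.
- The case $\zeta\in B_r(p)$ has the same bound, by time reversal of $S$.
- The case $y\in B_r(p)$ has the same bound, by translation invariance and the independence of Wilson's algorithm from the order of the walks.

The constants $c,C$ do not depend on $M$. For large $M$ we get
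$$\alpha(r)\ge R^{-2}\big(c\kappa(R)-3C\kappa(r)\big)\gtrsim\kappa(r)/r^2 .$$

**Step 3: $t(p,r)\gtrsim\alpha(3r)$ if $d\ge3$ and $B_{3r}(p)\subset\Lambda$.** Use the cycle-popping form of Wilson's algorithm in $\mathbb G$. Each site has a stack of independent uniform arrows. Popping cycles of top arrows, in any order, produces $T$ oriented towards $o$.

Place walkers at $p,p',p''$. A walker is *free* if it is at a site of $\Lambda$ whose top arrow is unrevealed. In one move, a free walker reveals this arrow and follows it. If the revealed arrows now contain a cycle, we pop it, leaving the new top arrows unrevealed.

Each move uses a fresh arrow. So we may take the walkers to follow three independent simple random walks, with pauses. After each move the revealed top arrows are acyclic, and at every $v\in\Lambda$ their degrees satisfy
$$\operatorname{out}(v)-\operatorname{in}(v)=\mathbf 1_{v\in\{p,p',p''\}}-\#\{\text{walkers at }v\}. \tag{6}$$

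Eventually no walker is free. Then (6) shows that the revealed arrows lead from $p,p',p''$ to $o$, so they give the three paths in $T$. It also shows that a site where two of these paths first meet holds a walker. Thus the median is $o$ or the final position of a walker.

First move only walkers that are inside $B_{3r}(p)$. This is the same procedure for the wired box $B_{3r}(p)$. On the event counted by $\alpha(3r)$, all three walkers leave that box, by (6). Now continue the procedure. By transience, with conditional probability bounded below, none of their three walks ever enters $B_r(p)$. The median is then outside $B_r(p)$. Sum over $p',p''$ and use (2). ∎

## 5. Variance bounds and proof of Theorem 2

Put $W(s)=\log(2s)$ for $d=2$, and $W(s)=\kappa(s)$ for $d\ge3$.

**Lemma 7.** Let $\rho\ge1$ be $1$-Lipschitz. Let $\beta>0$ satisfy $\beta(q)\lesssim\beta(p)$ whenever $|q-p|\le\rho(p)/2$. Suppose that $|g(p)|\le\beta(p)\rho(p)$ and $|\nabla g(e)|\le\beta(p)$ for all $p\in\Lambda$ and $e\ni p$. Then
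$$\operatorname{Var}X(g)\lesssim\sum_{p:\,g(p)\ne0}\beta(p)^2\,W(\rho(p)).$$

*Proof.* Let $\ell_p=\min\{\lceil\rho(p)/2d\rceil,\operatorname{dist}_\infty(p,\mathbb Z^d\setminus\Lambda)\}$. Then $B_{\ell_p-1}(p)\subset\Lambda$ and $|g(p)|\lesssim\beta(p)\ell_p$. When the second term of the minimum is smaller, the latter bound follows by summing $\nabla g$ along a shortest path out of $\Lambda$.

Assign each pair in (1) to an endpoint $p$ at which $|g|$ is larger. With the convention $|p-o|_\infty=\infty$,
$$|g(p)-g(q)|\lesssim\beta(p)\min(|p-q|_\infty,\ell_p).$$
By Proposition 6,
$$\sum_q\Theta(p,q)\min(|p-q|_\infty,\ell_p)^2=\sum_{r=0}^{\ell_p-1}(2r+1)\,t(p,r)\lesssim W(\rho(p)).$$
The edge terms of (1) assigned to $p$ contribute $O(\beta(p)^2)$. ∎

*Proof of Theorem 2.* For $\varphi_0$, take $g=G(0,\cdot)$, $Z=\{0\}$ and $r=L$. For the increment, take $g=G(0,\cdot)-G(y,\cdot)$, $Z=\{0,y\}$ and $r=|y|$.

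Comparison with the Green function of $\mathbb Z^d$, the maximum principle and (F5) show that Lemma 7 applies with
$$\rho=1+\operatorname{dist}(\cdot,Z),\qquad\beta=C\rho^{1-d}\min(1,r/\rho).$$
Summing over shells gives
$$\operatorname{Var}X(g)\lesssim\sum_{s\ge1}s^{1-d}\kappa(s)\min(1,r/s)^2 .$$
This is $O(\log r)$ for $d=3$, $O(\log\log r)$ for $d=4$, and $O(1)$ for $d\ge5$.

For the lower bound, choose $M$ large and then $\varepsilon$ small. Let $1\le|p|\le\varepsilon r$ and $s=\lceil M|p|\rceil$. Then $B_{3s}(p)\subset\Lambda$. By (F4),
$$g(p)\gtrsim|p|^{2-d},\qquad g(q)\le G(0,q)\le g(p)/2\quad\text{for }q\notin B_s(p).$$
All terms of (1) are nonnegative, so Proposition 6 gives
$$\operatorname{Var}X(g)\gtrsim\sum_{1\le|p|\le\varepsilon r}|p|^{2-2d}\kappa(|p|).$$
This has order $\log r$ for $d=3$ and $\log\log r$ for $d=4$. ∎

## 6. Two dimensions

### 6.1 A determinant formula

The set $\Lambda$ is connected. So is its complement, since each row meets $\Lambda$ in an interval. Hence the planar dual $\mathbb G^*$ of $\mathbb G$ is the subgraph of the dual square lattice formed by the edges $e^*$ crossing $e\in E$. The set $T^*=\{e^*:e\notin T\}$ is a uniform spanning tree of $\mathbb G^*$.

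Fix a dual vertex $u_0$. For $u\ne u_0$, let $\partial u$ be the cycle of $\mathbb G$ around $u$, with $u$ on its left. These cycles form a basis of the cycle space. Choose $\lambda$ with $\langle\lambda,\partial u\rangle=1$ for all $u\neq u_0$.

Every cycle is $\pm\sum_u\partial u$, summed over the side not containing $u_0$. So $\lambda$ is admissible in Theorem 4. The cycle $C_{T,e}$ crosses $T^*$ only at $e^*$. Therefore $\sigma_T(e)=1$ exactly when $e^*$, directed towards $u_0$ in $T^*$, crosses $e$ from left to right.

For adjacent dual vertices put $b(u,u')=\frac12\nabla g(e)$, where $e$ is oriented with $u$ on its left and $u'$ on its right. Theorem 4 becomes
$$X(g)\overset d=Y+Y',\qquad Y=\sum_{u\ne u_0}b(u,\operatorname{parent}(u)),\qquad Y'=\sum_{e\in T}\eta_e\nabla g(e). \tag{7}$$
Since $X(g)$ and $Y'$ have mean zero, so does $Y$. Also $\operatorname{Var}Y'\le\|\nabla g\|^2/12$. By Temperley's bijection, $Y$ is a linear statistic of a *uniformly* random domino tiling.

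Let $N$ be the inverse of the Laplacian of $\mathbb G^*$ on functions vanishing at $u_0$. The directed matrix-tree theorem, with weights $e^{zb(u,u')}$, gives
$$\mathbb Ee^{zY}=\det(I+A_z),\qquad A_z(u,v)=\sum_{u'\sim u}\big(e^{zb(u,u')}-1\big)\big(N(u,v)-N(u',v)\big). \tag{8}$$

### 6.2 Cumulants

**Proposition 8.** Let $D'$ be a bounded convex open set and let $K\subset D'$ be compact. Let $R$ be large, with $RD'\cap\mathbb Z^2\subset\Lambda$. For a set $Z$ of at most two sites, possibly empty, put
$$\rho=\min\{R,1+\operatorname{dist}(\cdot,Z)\},\qquad\Sigma=\sum_{p\in RD'\cap\mathbb Z^2}\rho(p)^{-2}.$$
Suppose $g$ is supported in $RK$, with first differences bounded by $C_0/\rho$ and second differences bounded by $C_0/\rho^2$. Then, for a suitable $u_0$, the decomposition (7) satisfies $\operatorname{Var}Y'\lesssim\Sigma$ and
$$\operatorname{Var}Y=\frac1{4\pi}\sum_e\nabla g(e)^2\log\rho(e)+O(\Sigma), \tag{9}$$
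where $\rho(e)$ is the value at the midpoint of $e$. For each $n\ge3$, the $n$-th cumulant of $Y$ is $O_n(\Sigma\log R)$. The constants depend only on $D'$, $K$ and $C_0$.

*Proof.* The bound on $Y'$ is immediate. Choose $u_0$ nearest to $Rs_0$, for a fixed $s_0\in D'\setminus K$. Let $J$ be the set of dual vertices whose unit square meets the support of $g$. The rows of $A_z$ outside $J$ vanish, so we restrict the matrix in (8) to $J\times J$.

**Step 1: the kernel.** We claim that for $u,v\in J$ and $u'\sim u$,
$$N(u,v)-N(u',v)=\Gamma(u'-v)-\Gamma(u-v)+O(1/R). \tag{10}$$
Take $\chi\in C_c^\infty(D')$ equal to $1$ near $K\cup\{s_0\}$, and set
$$h=N(\cdot,v)-\chi(\cdot/R)\big[\Gamma(\cdot-u_0)-\Gamma(\cdot-v)\big].$$
Let $f$ be the graph Laplacian of $h$ on all of $\mathbb G^*$. The sources at $v$ and $u_0$ cancel. So $f$ is supported where the cutoff varies, $|f|\lesssim R^{-2}$, and $\sum f=0$.

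Apply the discrete Poincaré inequality on a connected union of boundedly many squares of side $\asymp R$, lying in $RD'$ and covering the support of $f$. With $\bar h$ the average of $h$ on this union,
$$\|\nabla h\|^2=\langle f,h-\bar h\rangle\lesssim R\|f\|\,\|\nabla h\|\lesssim\|\nabla h\| .$$
Thus $\|\nabla h\|\lesssim1$. The discrete derivatives of $h$ are harmonic within distance $cR$ of $J$. The mean value inequality gives $|\nabla h|\lesssim1/R$ at $J$. Also $|\nabla\Gamma(\cdot-u_0)|\lesssim1/R$ there. This proves (10).

**Step 2: higher cumulants.** By (10), for $|z|\le1$,
$$|A_z(u,v)|\lesssim|z|\,\rho(u)^{-1}\langle u-v\rangle^{-1}.$$
The conjugate matrix $\widetilde A_z=\rho^{1/2}A_z\rho^{-1/2}$ is therefore bounded entrywise by $C|z|\mathcal M$, where
$$\mathcal M(u,v)=\rho(u)^{-1/2}\langle u-v\rangle^{-1}\rho(v)^{-1/2}.$$
Since $\rho(v)^{-3/2}\le R^{-3/2}+\sum_{x\in Z}\langle v-x\rangle^{-3/2}$, we have
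$$\sum_{v\in J}\langle u-v\rangle^{-1}\rho(v)^{-3/2}\lesssim\rho(u)^{-1/2}.$$
Schur's test with the weight $1/\rho$ gives $\|\mathcal M\|_{\rm op}\lesssim1$. By the AM–GM inequality,
$$\|\mathcal M\|_{\rm HS}^2\le\sum_{u,v\in J}\rho(u)^{-2}\langle u-v\rangle^{-2}\lesssim\Sigma\log R .$$

So on a disc $|z|\le c$ independent of $R$, we have $\|\widetilde A_z\|_{\rm op}\le\frac12$ and
$$\log\mathbb Ee^{zY}=\sum_{k\ge1}\frac{(-1)^{k+1}}k\operatorname{tr}\widetilde A_z^{\,k}. \tag{11}$$
The term $k=1$ is a linear function of $z$ plus $O(\Sigma)$. For $k\ge2$ use $|\operatorname{tr}\widetilde A_z^k|\le\|\widetilde A_z\|_{\rm op}^{k-2}\|\widetilde A_z\|_{\rm HS}^2$. These terms sum to $O(\Sigma\log R)$. Cauchy's estimate now bounds the cumulants.

**Step 3: the variance.** Let $A'$ and $A''$ be the derivatives of $A_z$ at $0$. By (11),
$$\operatorname{Var}Y=\operatorname{tr}A''-\sum_{u,v}A'(u,v)A'(v,u),\qquad\operatorname{tr}A''=O(\Sigma).$$
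Using $\rho(v)^{-1}\le R^{-1}+\sum_{x\in Z}\langle v-x\rangle^{-1}$, we get
$$\sum_{v\in J:\ |u-v|>\rho(u)/2}\rho(v)^{-1}|u-v|^{-2}\lesssim\rho(u)^{-1}.$$
Hence the pairs with $|u-v|>\rho(u)/2$ contribute $O(\Sigma)$.

For the remaining pairs write $\xi=u-v$ and $\rho=\rho(u)\asymp\rho(v)$. With $\mathbf e_1,\mathbf e_2$ the coordinate vectors, put
$$\mathbf b(u)=\big(b(u,u+\mathbf e_1),\,b(u,u+\mathbf e_2)\big),\qquad\mathbf k(\xi)=\frac{\xi}{2\pi|\xi|^2},\quad\mathbf k(0)=0 .$$
Antisymmetry of $b$ and the bound on second differences give
$$b(u,u-\mathbf e_i)=-\mathbf b_i(u)+O(\rho^{-2}),\qquad \mathbf b(v)=\mathbf b(u)+O(|\xi|\rho^{-2}).$$
By (10) and (F4), both $A'(u,v)$ and $-A'(v,u)$ equal
$$2\,\mathbf b(u)\cdot\mathbf k(\xi)+O\big(\rho^{-1}\langle\xi\rangle^{-2}+\rho^{-2}\big).$$
Therefore
$$-A'(u,v)A'(v,u)=4\big(\mathbf b(u)\cdot\mathbf k(\xi)\big)^2+O\big(\rho^{-2}\langle\xi\rangle^{-3}+\rho^{-3}\langle\xi\rangle^{-1}\big).$$
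This also holds for $v\notin J$, with the left side read as zero, because then $\mathbf b(v)=0$.

Sum over $|\xi|\le\rho/2$. The errors total $O(\rho^{-2})$. By lattice symmetry the main term is
$$\frac{|\mathbf b(u)|^2}{2\pi^2}\sum_{0<|\xi|\le\rho/2}|\xi|^{-2}=\frac{|\mathbf b(u)|^2}{\pi}\log\rho+O(\rho^{-2}).$$
Finally, $4|\mathbf b(u)|^2$ is the sum of $\nabla g(e)^2$ over the right and top sides of the square $u$. Summing over $u$ gives (9). ∎

In particular, if $\operatorname{Var}Y\asymp\Sigma\log R\to\infty$, then all cumulants of order at least three of $Y/\sqrt{\operatorname{Var}Y}$ tend to zero. So $Y$ is asymptotically normal.

### 6.3 Proof of Theorem 1

In each case we write the relevant function as $g_1+g_2$. We apply Proposition 8 to $g_1$ and Lemma 7 to $g_2$.

**(a)** Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in a small disc inside $D$. Put
$$g_1=\chi(\cdot/L)\Big(\frac{\log L}{2\pi}-\Gamma\Big),\qquad g_2=G(0,\cdot)-g_1 .$$
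By (F4), the maximum principle and (F5), $|g_2|\lesssim1$ and $|\nabla g_2|\lesssim1/L$. Lemma 7 with $\rho\equiv L$ gives $\operatorname{Var}X(g_2)\lesssim\log L$.

Apply Proposition 8 to $g_1$ with $R=L$ and $Z=\{0\}$. Then $\Sigma\asymp\log L$, and
$$\operatorname{Var}Y=\frac1{4\pi}\sum_{1\le|p|\le L}\frac{\log|p|}{4\pi^2|p|^2}+O(\log L)=\frac{\log^2L}{16\pi^2}+O(\log L).$$
So $Y$ is asymptotically normal. Under the representation of Theorem 4, $\varphi_0-Y$ has $L^2$ norm $O(\sqrt{\log L})$. This proves (a).

**(b)** Let $r=|y|$. Take a smooth $\chi$ equal to $1$ on the disc of radius $2$ and supported in the disc of radius $3$. Put
$$g_1=\chi(\cdot/r)\big(\Gamma(\cdot-y)-\Gamma\big),\qquad g_2=G(0,\cdot)-G(y,\cdot)-g_1 .$$
The function $G(0,\cdot)-G(y,\cdot)-\Gamma(\cdot-y)+\Gamma$ is harmonic in $\Lambda$, with boundary values $O(r/L)$. Together with (F5), this gives
$$|g_2(p)|\lesssim\frac r{r+|p|},\qquad|\nabla g_2(p)|\lesssim\frac r{(r+|p|)^2}.$$
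Lemma 7 with $\rho(p)=r+|p|$ gives $\operatorname{Var}X(g_2)\lesssim\log r$.

For bounded $r$ the variable $X(g_1)$ is bounded. For large $r$, apply Proposition 8 with $R=r$ and $Z=\{0,y\}$. Now $\Sigma\asymp\log r$. Each of the two singular points contributes $\log^2r/(16\pi^2)+O(\log r)$ to (9). Conclude as in (a).

**(c)** We may assume $F\neq0$. The sum $L^{-2}\sum_xF(x/L)\varphi_x$ equals $X(g)$ with $g=G[L^{-2}F(\cdot/L)]$. By (F4), (F5) and smoothness of $F$, we have $|\nabla g|\lesssim1/L$ everywhere. Second differences of $g$ are $O(L^{-2})$ on the $L$-dilate of each compact subset of $D$. By convergence of the discrete Green function,
$$\|\nabla g\|^2\to V_F:=\iint F(s)G_D(s,t)F(t)\,ds\,dt .$$

Take $\chi_\varepsilon\in C_c^\infty(D)$ with values in $[0,1]$, equal to $1$ at distance at least $\varepsilon$ from $\partial D$, and with gradient $O(1/\varepsilon)$. Put $g_1=\chi_\varepsilon(\cdot/L)g$ and $g_2=g-g_1$.

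For $L\ge1/\varepsilon$, the function $g_2$ is supported on $O(\varepsilon L^2)$ sites, on which $|g|\lesssim\varepsilon$. Hence $|\nabla g_2|\lesssim1/L$, uniformly in $\varepsilon$. It follows that $\|\nabla g_1\|^2=\|\nabla g\|^2+O(\varepsilon)$. Lemma 7 gives $\operatorname{Var}X(g_2)\lesssim\varepsilon\log L$.

Apply Proposition 8 to $g_1$ with $R=L$ and $Z=\emptyset$. Here $\Sigma\asymp1$. So $X(g_1)$ is asymptotically normal, with variance
$$\frac{\log L}{4\pi}\big(V_F+O(\varepsilon)+o(1)\big).$$
Let $L\to\infty$ and then $\varepsilon\to0$. ∎

## 7. Proof of Corollary 3

For $D=\{|s_1|+|s_2|<1\}$, the graph $\mathbb G^*$ is the Aztec diamond graph of order $L$. Its bounded faces are the sites of $\Lambda$. Orient $E$ so that $w=\nabla a$, and fix a domino tiling $m^0$.

For a soft configuration $m$, the difference $m-m^0$ is an integer divergence-free flow on $\mathbb G^*$. So $m=m^0+\nabla n$ for a unique height function $n\in\mathbb Z^\Lambda$, and every $n$ occurs.

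Let $\nabla h^0$ be the orthogonal projection of $m^0$ onto the gradients. Since $\sum_em_e$ is constant, we have, up to terms not depending on $m$,
$$\mathcal H(m)=\tfrac12\|m+\nabla a\|^2=\tfrac12\|\nabla(n+a+h^0)\|^2 .$$
The variables $a_x+h^0_x$ are independent and uniform modulo $1$. Thus, for the minimizing $n$, the field $n+a+h^0$ has the law of $\varphi$. The function $h^0$ is deterministic. The bounded field $a$ does not affect any of the asymptotics in Theorem 1. ∎

## References

- [A] O. Amini, *Lattice of integer flows and poset of strongly connected orientations*, arXiv:1007.2456.
- [ASS] A. Asselah, B. Schapira, P. Sousi, *Capacity of the range of random walk on* $\mathbb Z^d$, Trans. Amer. Math. Soc. 370 (2018).
- [BBY] S. Backman, M. Baker, C. H. Yuen, *Geometric bijections for regular matroids, zonotopes, and Ehrhart theory*, Forum Math. Sigma 7 (2019).
- [BHN] R. Bacher, P. de la Harpe, T. Nagnibeda, *The lattice of integral flows and the lattice of integral cuts on a finite graph*, Bull. Soc. Math. France 125 (1997).
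- [BPZ] A. Bufetov, L. Petrov, P. Zografos, *Domino tilings of the Aztec diamond in random environment and Schur generating functions*, arXiv:2507.08560.
- [CGL] R. Chitra, T. Giamarchi, P. Le Doussal, *Disordered periodic systems at the upper critical dimension*, Phys. Rev. B 59 (1999).
- [CO] J. Cardy, S. Ostlund, *Random symmetry-breaking fields and the XY model*, Phys. Rev. B 25 (1982).
- [DEHP] B. Dembin, D. Elboim, D. Hadas, R. Peled, *Minimal surfaces in random environment*, arXiv:2401.06768.
- [dJS] R. de Jong, F. Shokrieh, *Tropical moments of tropical Jacobians*, arXiv:1810.02639.
- [DVP] M. Duits, R. Van Peski, *The Gamma-disordered Aztec diamond*, arXiv:2512.03033.
- [GL] T. Giamarchi, P. Le Doussal, *Elastic theory of flux lattices in the presence of weak disorder*, Phys. Rev. B 52 (1995).
- [GS] C. Garban, A. Sepúlveda, *Statistical reconstruction of the Gaussian free field and KT transition*, arXiv:2002.12284.
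- [LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
- [LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
- [LPS] R. Lyons, Y. Peres, O. Schramm, *Markov chain intersections and the loop-erased walk*, Ann. Inst. H. Poincaré Probab. Statist. 39 (2003).
- [MT] Q. Moulard, F. Toninelli, *Dimers with layered disorder*, arXiv:2507.11964.
- [N] T. Nattermann, *Scaling approach to pinning: charge density waves and giant flux creep in superconductors*, Phys. Rev. Lett. 64 (1990).
- [P+] A. Perret, Z. Ristivojevic, P. Le Doussal, G. Schehr, K. J. Wiese, *Super-rough glassy phase of the random field XY model in two dimensions*, Phys. Rev. Lett. 109 (2012).
- [RB] H. Rieger, U. Blasum, *Ground state properties of solid-on-solid models with disordered substrates*, arXiv:cond-mat/9608136.
- [S] G. C. Shephard, *Combinatorial properties of associated zonotopes*, Canad. J. Math. 26 (1974).
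- [TD] J. Toner, D. P. DiVincenzo, *Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder*, Phys. Rev. B 41 (1990).
- [ZMS] C. Zeng, A. A. Middleton, Y. Shapir, *Ground-state roughness of the disordered substrate and flux lines in* $d=2$, arXiv:cond-mat/9609029.
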